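\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem{rem}[prop]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\KK}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\rmd}{\mathrm d}
\newcommand{\rme}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Open books for Reeb flows]{Every Reeb flow in dimension three
has a rational open book}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every contact form on a closed $3$-manifold is adapted
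to a rational open book: finitely many periodic Reeb orbits form the
positively oriented binding, and the Reeb flow is transverse to the
pages. No non-degeneracy or genericity is assumed. In particular,
every Reeb flow on a closed $3$-manifold has a Birkhoff section, and
the strong Weinstein conjecture holds in dimension three. The proof
inflates the contact form along an invariant measure and detects the
effect with the Weyl law of embedded contact homology.
\end{abstract}

\subjclass[2020]{53D35; 37C27, 37E30, 57K33}

\maketitle

\section{Introduction}
The ball theorem of Geiges and Zehmisch~\cite{GZ} finds a periodic
Reeb orbit on the concave end of a symplectic cobordism to the
standard $3$-sphere. In the sequel~\cite{GZ2}, cobordisms in higher
dimensions are shown to yield a null-homologous collection of periodic
orbits. The \emph{strong Weinstein conjecture} asserts that such a
collection exists for every contact form on every closed manifold. It
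was formulated by Abbas--Cieliebak--Hofer~\cite{ACH}, who proved it
for planar contact $3$-manifolds. Taubes's proof~\cite{Ta} of the
Weinstein conjecture in dimension three gives the strong version when
the first Chern class of the contact structure is torsion.

For dynamics, the most useful null-homology is a \emph{Birkhoff
section}: a compact surface bounded by periodic orbits whose interior
is embedded and transverse to the flow, and which meets every orbit
within bounded time. It reduces the flow to a surface diffeomorphism.
Such sections exist for dynamically convex Reeb flows on~$S^3$, by
Hofer--Wysocki--Zehnder~\cite{HWZ}, and for Riemannian geodesic flows
on closed orientable surfaces, by Alves--Mazzucchelli~\cite{AM}.
Following the work of Colin--Dehornoy--Rechtman~\cite{CDR} on broken
books, their existence for \emph{generic} Reeb flows was shown by
Contreras--Mazzucchelli~\cite{CM} and by
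Colin--Dehornoy--Hryniewicz--Rechtman~\cite{CDHR}.

Our main result, the `open book theorem', says that every contact form
on a closed $3$-manifold is adapted to a rational open book. It has
the following consequences, all without any hypothesis on the contact
form or the contact structure:
\begin{itemize}
\item[-] Existence of a Birkhoff section, with positive boundary.
\item[-] The strong Weinstein conjecture in dimension three.
\item[-] Two or infinitely many periodic orbits.
\item[-] Positive entropy, unless the manifold is a connected sum of
graph manifolds.
\end{itemize}

By a classical criterion, it suffices to show that every
null-homologous invariant measure $\nu$ links positively with a
null-homologous collection of periodic orbits. For generic flows,
\cite{CDHR} derives such linking from Irie's equidistribution
theorem~\cite{Ir} and the relation between action and
linking~\cite{BHS}. We shall instead add the flux of $\nu$ to
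$\rmd\alpha$, in analogy with the inflation of a symplectic form along
a curve~\cite{LM}. This increases the contact volume, but changes the
direction of the flow arbitrarily little. The Weyl law~\cite{CGHR}
then forces some periods to increase, and that increase is a linking
number.

The theorems are stated in Section~\ref{s:thm} and the corollaries in
Section~\ref{s:cor}. Section~\ref{s:proof} reduces the theorems to
three propositions. The inflation is constructed in
Section~\ref{s:infl} and used in Section~\ref{s:ech} to prove two of
them. The third serves to deal with non-torsion Chern classes. It is
proved in Section~\ref{s:hom} by methods of surface dynamics.

\section{The open book theorem}\label{s:thm}
Throughout, $M$ is a closed connected $3$-manifold with a smooth
contact form~$\alpha$, contact structure $\xi=\ker\alpha$ and Reeb
vector field~$R$. We orient $M$ by $\mu:=\alpha\wedge\rmd\alpha$ and
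set $V:=\int_M\mu$. Closed orbits are understood to be embedded. An
\textbf{orbit set} is a finite sum of closed orbits with positive
integer multiplicities.

For a finite union $L$ of closed orbits, let $M_L$ be the compact
manifold obtained by replacing each point of $L$ by its circle of
normal directions. These circles, oriented by $\rmd\alpha$, are the
\emph{meridians}. The Reeb flow lifts to a smooth flow on $M_L$ that
maps meridians to meridians.

\begin{defn}
A \textbf{rational open book adapted to} $\alpha$ consists of a
non-empty finite union $L$ of closed orbits, the \emph{binding}, and a
fibration $p\colon M_L\to S^1$ such that $\rmd p$ is positive on $R$
everywhere on $M_L$, and positive along the meridians.
\end{defn}

Such an open book supports $\xi$ in the sense of~\cite{BEV}.

\begin{thm}[The open book theorem]\label{t:book}
Every contact form on $M$ admits an adapted rational open book. The
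binding can be chosen to contain any given finite collection of closed
orbits.
\end{thm}

On the way we prove the following.

\begin{thm}\label{t:group}
Every closed orbit is contained in an orbit set that is
null-homologous over~$\Z$.
\end{thm}

\begin{rem}
The word `rational' cannot be dropped. The quotient $L(5,2)$ of an
irrational ellipsoid has just two closed orbits $\gamma_1,\gamma_2$,
and none of $\gamma_1$, $\gamma_2$, $\gamma_1\pm\gamma_2$ is
null-homologous over~$\Z$. We do not know whether on $S^3$ the pages
can always be chosen embedded up to the boundary.
\end{rem}

\section{Corollaries of the open book theorem}\label{s:cor}
\subsection{Surfaces of section}
\begin{cor}
Every Reeb flow on $M$ has a Birkhoff section whose oriented boundary
is positively tangent to the flow.
\end{cor}

\begin{proof}
A fibre of $p$ is transverse to $\partial M_L$ and to the meridians,
so it projects to an immersed surface in $M$ with embedded interior.
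Its boundary covers $L$ positively. The return time is bounded because
$M_L$ is compact.
\end{proof}

The boundary of this surface gives the next statement.

\begin{cor}[Strong Weinstein conjecture]\label{c:sw}
Every contact form on $M$ has a non-empty null-homologous orbit
set.\qed
\end{cor}

\subsection{Reeb dynamics}
The following was proved by
Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu~\cite{CGHHL2} for
$c_1(\xi)$ torsion, and in \cite{CDR} for non-degenerate~$\alpha$. We
reduce the general case to the former. The two proofs below use the
terminology of Section~\ref{s:hom}.

\begin{cor}
Every Reeb flow on $M$ has two or infinitely many closed orbits.
\end{cor}

\begin{proof}
There are at least two~\cite{CGH}. Suppose their number is finite and
at least three, and put them all into the binding. Then the return map
has no interior periodic points. So it has no pseudo-Anosov piece and,
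by~(T1), no twisted curve. Hence all closed orbits represent positive
multiples of one class in $H_1(M;\R)$, which is zero by
Corollary~\ref{c:sw}. Thus the class $\Gamma$ of
Section~\ref{s:proof} is torsion, and so is $c_1(\xi)$. This
contradicts~\cite{CGHHL2}.
\end{proof}

The next corollary is likewise due to \cite{CDR} in the non-degenerate
case.

\begin{cor}
If $M$ is not a connected sum of graph manifolds, for instance if $M$
is hyperbolic, then every Reeb flow on $M$ has positive topological
entropy.
\end{cor}

\begin{proof}
If the entropy vanishes, the return map has no pseudo-Anosov piece.
Then $M_L$ is a graph manifold, and its Dehn filling $M$ is a
connected sum of such.
\end{proof}

\section{Proof of the theorems}\label{s:proof}
By a \emph{measure} we mean a finite Borel measure invariant under the
flow. We write $\|\nu\|$ for the mass of~$\nu$, or for the total
variation if $\nu$ is signed. The formula
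\[ \int_M\beta\wedge\omega_\nu=\int_M\beta(R)\,\rmd\nu \]
defines a closed $2$-form $\omega_\nu$ with measure coefficients, and
hence a class $[\nu]\in H_1(M;\R)$. For example,
$\omega_\mu=\rmd\alpha$ and $[\mu]=0$. A closed orbit is regarded as a
measure whose mass is the period. A \emph{weighted link} is a real
linear combination of closed orbits. For measures and weighted links,
`null-homologous' refers to real coefficients.

Let $\Lambda=\sum a_i\gamma_i$ be a null-homologous weighted link
supported in~$L$. There is a closed $1$-form $\eta_\Lambda$ on $M_L$
with period $a_i$ on the meridians of~$\gamma_i$. Its cohomology class
is unique up to $H^1(M;\R)$, and by Stokes
\begin{equation}\label{e:stokes}
\int_M\eta_\Lambda\wedge\rmd\beta=\int_\Lambda\beta
\quad\text{for all smooth $1$-forms $\beta$ on $M$.}
\end{equation}
Every measure $\nu$ lifts to a measure $\tilde\nu$ on~$M_L$. On a
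boundary torus the flow is the suspension of a circle diffeomorphism,
which has a unique rotation number, so all lifts are homologous. For
null-homologous $\nu$ we can therefore define
\[ \lk(\Lambda,\nu):=\int_{M_L}\eta_\Lambda(R)\,\rmd\tilde\nu. \]
This is independent of $L$ and bilinear. It is weak-$*$ continuous in
$\nu\geq0$, since lifts of a convergent sequence subconverge to a lift
of the limit.

The class $c_1(\xi)$ is even, so we can fix $\Gamma\in H_1(M;\Z)$ with
$2\Gamma$ Poincar\'e dual to $-c_1(\xi)$. Let $\OO$ be the set of
orbit sets in the class~$\Gamma$. It contains elements of arbitrarily
large mass, by (E1) and (E3) in Section~\ref{s:ech}. Fix
$\Theta_0\in\OO$.

\begin{prop}\label{p:link}
For every null-homologous measure $\nu\neq0$ we have
\[ \sup_{\Theta\in\OO}\lk(\Theta-\Theta_0,\nu)=\infty. \]
\end{prop}

\begin{prop}\label{p:mult}
Let $\gamma$ be a closed orbit such that $-[\gamma]$ is the class of a
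measure. Then $\gamma$ occurs with arbitrarily high multiplicity in
elements of~$\OO$.
\end{prop}

\begin{prop}\label{p:rev}
Suppose that some $M_L$ fibres over $S^1$ transversely to the flow.
Then $-[\gamma]$ is the class of a measure for every closed
orbit~$\gamma$.
\end{prop}

The passage from linking to fibrations goes back to
Schwartzman~\cite{Sch}; compare \cite{Gh,Hr,CDHR}.

\begin{lem}\label{l:crit}
Let $\mathcal S$ be a convex set of null-homologous weighted links
such that every null-homologous measure $\nu\neq0$ links positively
with some element of~$\mathcal S$. Then there are
$\Lambda\in\mathcal S$, with support $L\neq\emptyset$, and a fibration
$p\colon M_L\to S^1$ with $\rmd p(R)>0$, such that along each meridian
$\rmd p$ has the sign of the corresponding weight.
\end{lem}

\begin{proof}
The set $\mathcal P$ of null-homologous probability measures is
compact and convex, and it contains~$\mu/V$. So there are
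$\Lambda_1,\dots,\Lambda_n\in\mathcal S$ such that the image of
$\mathcal P$ under $\nu\mapsto(\lk(\Lambda_i,\nu))_i$ misses the
closed negative orthant. A separating linear form gives a convex
combination $\Lambda$ of the $\Lambda_i$ with $\lk(\Lambda,\,.\,)>0$
on~$\mathcal P$.

As $\tilde\nu$ ranges over the probability measures on $M_L$, the
pairs
\[ \Bigl([\tilde\nu],\int\eta_\Lambda(R)\,\rmd\tilde\nu\Bigr)
\in H_1(M;\R)\times\R \]
form a compact convex set that meets $\{0\}\times\R$ but not
$\{0\}\times(-\infty,0]$. Separating once more, we can add a closed
form on $M$ to $\eta_\Lambda$ so that all these integrals become
positive. After adding an exact form, $\eta_\Lambda$ has constant
coefficients on the boundary tori. Its average over a long time
interval of the flow is then positive on $R$ and has the required
signs on the meridians. These conditions are open. So we may make the
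cohomology class rational, and a multiple of the form equals~$\rmd p$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:book} and~\ref{t:group}]
By Proposition~\ref{p:link}, the lemma applies to the set of all
null-homologous weighted links. So the hypothesis of
Proposition~\ref{p:rev} holds. By Proposition~\ref{p:mult}, for every
closed orbit $\gamma$ and every $m\in\N$ there is an orbit set in the
integral class $\Gamma-m[\gamma]$. Write
$\Theta_0=\gamma_1+\dots+\gamma_l$, with repetitions. Take $m=l+1$ and
add up these orbit sets for $\gamma_1,\dots,\gamma_l$. The result has
class $-\Gamma$. Adding to it an orbit set of class $\Gamma-[\gamma]$
gives one of class $-[\gamma]$. This proves Theorem~\ref{t:group}.

Given finitely many closed orbits, we can now choose an orbit set
$\Theta_1$ of class $-\Gamma$ containing them all. By
Proposition~\ref{p:link}, the lemma applies to the convex hull of the
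links $\Theta+\Theta_1$, $\Theta\in\OO$. All their weights are
positive, which proves Theorem~\ref{t:book}.
\end{proof}

\begin{rem}
If $c_1(\xi)$ is torsion, the elements of $\OO$ are null-homologous
over~$\R$. The existence of an adapted open book then follows from
Proposition~\ref{p:link} and Lemma~\ref{l:crit} alone.
\end{rem}

\section{Inflation along a measure}\label{s:infl}
\subsection{Primitives}
A \emph{flow box} is a chart with coordinates $(z,x,y)$, ranging over
a product of intervals, in which $\alpha=\rmd z+x\,\rmd y$. Write
$w=x+iy$. In a flow box a signed measure $\nu$ has the form
$\rmd z\otimes\bar\nu$, and
\begin{equation}\label{e:sigma}
\sigma_\nu:=\frac1{2\pi}\int\rmd_w\arg(w-w')\,\rmd\bar\nu(w')
\end{equation}
is an integrable $1$-form with $\rmd\sigma_\nu=\omega_\nu$ and
$\sigma_\nu(R)=0$. We call $\nu$ \emph{diffuse} if it gives no mass to
any closed orbit. Then $\bar\nu$ has no atoms. Fix a metric on $M$,
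and let $h_\nu$ be the harmonic form cohomologous to~$\omega_\nu$.

\begin{lem}\label{l:prim}
There are integrable $1$-forms $\beta_\nu$, linear in~$\nu$, with
\[ \rmd\beta_\nu=\omega_\nu-h_\nu
\quad\text{and}\quad |\beta_\nu(R)|\leq C\|\nu\|. \]
For a closed orbit $\gamma$, the form $\beta_\gamma$ is smooth
on~$M_\gamma$. For diffuse~$\nu$, locally in any flow box $\beta_\nu$
is the sum of $\sigma_\nu$, a smooth form, and a form $\rmd u$ with
$u$ and $Ru$ continuous.
\end{lem}

\begin{proof}
Near a common point of two flow boxes, the transverse coordinates are
related by an orientation-preserving diffeomorphism~$\psi$. For
$w\neq w'$ in a small disc, the function
$\arg(\psi(w)-\psi(w'))-\arg(w-w')$ has a single-valued branch. This
is smooth on the blow-up along the diagonal, and hence bounded. The
mass outside the disc contributes smooth closed forms. So the two
forms $\sigma_\nu$ differ locally by $\rmd f$, where $Rf=0$ and
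$|f|\leq C\|\nu\|$. If $\nu$ is diffuse, $f$ is continuous by
dominated convergence. If $\nu=\gamma$, then $f$ is smooth
on~$M_\gamma$.

Cover $M$ by finitely many flow boxes $B_i$, with a subordinate
partition of unity~$\chi_i$. Let $\beta'$ be the coexact primitive of
$\omega_\nu-h_\nu$. On $B_i$ write
$\beta'=\sigma_\nu+\kappa_i+\rmd g_i$ with a smooth form $\kappa_i$
and a distribution~$g_i$, both depending linearly and continuously
on~$\nu$. Locally, $g_i-g_j$ is the sum of a function $f$ as above and
a smooth function of $C^1$-norm $O(\|\nu\|)$. Set
$\beta_\nu:=\beta'-\rmd\sum_j\chi_jg_j$. On $B_i$ this equals
$\sigma_\nu+\kappa_i+\rmd u$ with $u=\sum_j\chi_j(g_i-g_j)$, and all
assertions follow.
\end{proof}

For a null-homologous weighted link we may take
$\eta_\Lambda=\beta_\Lambda$. Hence
\begin{equation}\label{e:bound}
|\lk(\Lambda,\nu)|\leq C\|\Lambda\|\,\|\nu\|
\end{equation}
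for all null-homologous signed measures~$\nu$.

\begin{rem}\label{r:finite}
Every null-homologous measure can be approximated in total variation
by null-homologous measures that give mass to only finitely many
closed orbits. Indeed, let $\gamma_1,\gamma_2,\dots$ be the closed
orbits of positive mass, and choose $j_0$ such that
$[\gamma_1],\dots,[\gamma_{j_0}]$ span all their classes. Discard a
tail of the sequence, and restore the homology class by a small change
in the first $j_0$ weights.
\end{rem}

\subsection{The inflated contact forms}
For a $1$-form $\alpha'$ with $\alpha\wedge\rmd\alpha'>0$, let
$X(\alpha')$ be the vector field in $\ker\rmd\alpha'$ with
$\alpha(X(\alpha'))=1$. If $\alpha'(X(\alpha'))>0$, then $\alpha'$ is
a contact form, and $X(\alpha')$ directs its Reeb flow.

\begin{prop}\label{p:infl}
Let $\nu\neq0$ be a null-homologous measure that gives mass to only
finitely many closed orbits, and let $0<\delta<1$. There are a
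continuous function $b$ and smooth $1$-forms $\beta_n$ on $M$ with
$\alpha\wedge\rmd\beta_n\geq0$ and the following properties.
\begin{itemize}
\item[(I1)] The vector fields $X_{n,s}:=X(\alpha+s\beta_n)$ converge
to~$R$, uniformly on $M$ and in $s\geq0$, and
$|\beta_n(X_{n,s})-b|\leq\delta$.
\item[(I2)] $\int_\Lambda\beta_n\to\lk(\Lambda,\nu)$ for every
null-homologous weighted link~$\Lambda$.
\item[(I3)] Put $t:=1/(2\max|b|+2)$, so that
$(\alpha+s\beta_n)(X_{n,s})\geq1/2$ for $s\in[0,t]$. There is a finite
disjoint union $(B,\omega)$ of standard symplectic $4$-balls with
$\int_B\omega^2\geq V+t\|\nu\|/2$ which, for every~$n$, embeds
symplectically in
\[ \bigl((0,1)\times M,\;\rmd(r(\alpha+t\beta_n))\bigr). \]
\end{itemize}
\end{prop}

\begin{proof}
Write $\nu=\nu_0+\sum_{j=1}^la_j\gamma_j$ with $\nu_0$ diffuse.

\smallskip
\textbf{Step 1: The diffuse part.}
Choose a framing $E_1,E_2,E_3$ of~$M$. For $v\in\R^3$ let $\psi_v$ be
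the time-one map of $\sum v_iE_i$. Fix a compactly supported smooth
probability density $q$ on $\R^3$. The smoothing operator
\[ J_\eps\beta:=\int\psi_{\eps v}^*\beta\;q(v)\,\rmd v \]
commutes with~$\rmd$. Since
$(\psi_{\eps v})_*R=R+O(\eps)$, we have
$J_\eps\omega_{\nu_0}=e_0\,i_{X_0}\mu$ with
\[ \alpha(X_0)=1,\quad X_0=R+O(\eps),\quad 0\leq e_0=o(\eps^{-2}). \]
The last estimate holds uniformly because $\bar\nu_0$ has no atoms.
For the same reason, the mean of $|\sigma_{\nu_0}|$ over a ball of
radius $O(\eps)$ is at most
\[ C\int\frac{\rmd\bar\nu_0(w')}{\eps+|w-w'|}=o(\eps^{-1}), \]
uniformly in the centre. As $\sigma_{\nu_0}(R)=0$, this gives
$J_\eps\sigma_{\nu_0}=o(\eps^{-1})$ and
$(J_\eps\sigma_{\nu_0})(R)=o(1)$.

If $u$ and $Ru$ are continuous, then $\rmd J_\eps u=o(\eps^{-1})$ and
$RJ_\eps u\to Ru$ uniformly. The latter is Friedrichs's lemma: the
commutators $[R,J_\eps]$ are uniformly bounded on $C^0$ and tend to
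zero on smooth functions.

Let $\beta^0$ be the sum of $J_\eps\beta_{\nu_0}$ and a primitive of
$J_\eps h_{\nu_0}-h_{\nu_0}$ of size $O(\eps)$. By Lemma~\ref{l:prim},
\[ \rmd\beta^0=e_0\,i_{X_0}\mu-h_{\nu_0},\quad
\beta^0=o(\eps^{-1}),\quad
\beta^0(R)\to\beta_{\nu_0}(R)\ \text{uniformly}. \]
Choose $\eps'=\eps'(\eps)\to0$ with $\eps'/\eps\to\infty$ so slowly
that
\begin{equation}\label{e:slow}
\eps'\sup|\beta^0|\to0\quad\text{and}\quad(\eps')^2\sup e_0\to0.
\end{equation}

\smallskip
\textbf{Step 2: The closed orbits.}
Use cylindrical coordinates $(\tau,\rho,\theta)$ near $\gamma_j$,
where $\tau$ is the time along~$\gamma_j$. There we can write
$\beta_{\gamma_j}=\zeta+\kappa$, with $\kappa$ smooth on $M$ and
$\zeta$ closed and of period one on the meridians. By moving a
multiple of $\rmd\tau$ from $\zeta$ to~$\kappa$, we arrange that
$\zeta(R)$ has mean zero along the flow on $\partial M_{\gamma_j}$.

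On this torus, $\zeta$ is cohomologous to a long time average of a
form with constant coefficients. So, after adding an exact form on
$M_{\gamma_j}$ to $\beta_{\gamma_j}$, we may assume that near the
torus $\zeta(\partial_\theta)>0$ and $a_j|\zeta(R)|<\delta/4$.

Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on
$[2,\infty)$, with $\chi'>0$ on $(1,2)$. Define a smooth form
$\beta^j$ on $M$ by replacing $\zeta$ with $\chi(\rho/\eps')\,\zeta$
in $\beta_{\gamma_j}$. Then $\beta^j=O(1/\eps')$ and
\[ \rmd\beta^j+h_{\gamma_j}=\rmd\chi\wedge\zeta=e_j\,i_{X_j}\mu, \]
where $e_j\geq0$, $\alpha(X_j)=1$, $X_j=R+O(\eps')$ and
$\zeta(X_j)=0$.

\smallskip
\textbf{Step 3: Properties (I1) and (I2).}
For a sequence $\eps_n\to0$ set $\beta_n:=\beta^0+\sum a_j\beta^j$. We
discard finitely many $n$ where necessary. Since $h_\nu=0$, we have
\[ \rmd\beta_n=e_0\,i_{X_0}\mu+\sum_j a_je_j\,i_{X_j}\mu. \]
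So $\alpha\wedge\rmd\beta_n\geq0$. At each point, $X_{n,s}$ is a
convex combination of $R$, $X_0$ and, in the $j$th tube,~$X_j$.

By \eqref{e:slow}, the values of $\beta^0$ on these three vectors
agree up to $o(1)$. So do the values of $\beta^j$ on $R$ and $X_0$,
because $\eps/\eps'\to0$. In the $j$th tube, $a_j\chi\zeta$ vanishes
on $X_j$ and has absolute value less than $\delta/4$ on~$R$. The
function
\[ b^*:=\beta_{\nu_0}(R)+\sum_j a_j\beta_{\gamma_j}(R) \]
is within $\delta/4$ of a continuous function $b$ on~$M$. Now (I1)
follows.

For (I2) we use \eqref{e:stokes}, with $L$ containing the~$\gamma_j$.
The form $\rmd\chi\wedge\zeta$ represents the homology class on the
boundary torus that is annihilated by $\zeta$ and projects
to~$\gamma_j$. This is the class of a lift of the measure~$\gamma_j$.
The diffuse part contributes
\[ \int\Bigl(\int\bigl((\psi_{\eps v}^{-1})^*\eta_\Lambda\bigr)(R)\,
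q(v)\,\rmd v\Bigr)\rmd\nu_0. \]
Away from $L$ the inner integral converges to $\eta_\Lambda(R)$. It is
uniformly bounded, since $\eta_\Lambda(R)$ is bounded and
$|\eta_\Lambda|=O(1/\rho)$ has mean $O(1/\eps)$ over $\eps$-balls. As
$\nu_0(L)=0$, this proves~(I2). We also note that
\begin{equation}\label{e:mean}
\int_Mb^*\mu=\lim\int_M\beta_n\wedge\rmd\alpha
=\lim\int_M\alpha\wedge\rmd\beta_n=\|\nu\|.
\end{equation}

\smallskip
\textbf{Step 4: Property (I3).}
Observe that $b^*$, $b$ and $t$ do not depend on the framing. Choose
finitely many disjoint closed flow boxes that avoid the $\gamma_j$ and
cover $M$ up to a set of small volume. Take the framing to be the
coordinate framing near these boxes.

Near such a box $[z_0,z_1]\times Q$, the operator $J_\eps$ is a
convolution. Hence $\beta_n=\sigma_n+\rmd u_n$ there, where $\sigma_n$
is the form \eqref{e:sigma} for a convolution of~$\bar\nu_0$, and
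$u_n$ converges uniformly to a continuous function $u$ with
$\partial_zu=b^*$.

Cut $Q$ into small rectangles. On one of them,
$Q'=[x_0,x_1]\times[y_0,y_1]$, write
\[ x\,\rmd y+t\sigma_n=F_n\,\rmd y+\rmd f_n. \]
Here $f_n$ is obtained by integrating the left-hand side from
$(x_0,y_0)$, first in the $y$-direction and then in the $x$-direction.
Thus $F_n(x_0,y)=0$ and $\partial_xF_n\geq1$. The integral of
$2\pi\sigma_n$ over a segment is the integral of the angle under which
that segment is seen. Since $\bar\nu_0$ has no atoms, this is small
for short segments, uniformly in~$n$. So $f_n$ is uniformly small if
$Q'$ is small.

With $G_n(y):=F_n(x_1,y)$, the coordinates
\[ z'=z+tu_n+f_n,\qquad y'=\int_{y_0}^yG_n,\qquad r'=rF_n/G_n \]
turn $r(\alpha+t\beta_n)$ into $r\,\rmd z'+r'\,\rmd y'$. For
large~$n$, the part of $(0,1)\times M$ over $[z_0,z_1]\times Q'$
therefore contains a copy of the fixed domain
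\[ \{0<r'<r<1,\;\;0<z'<\ell,\;\;0<y'<\area Q'\}. \]
By taking $Q'$ small, we can make $\ell$ as close as we like to the
mean over $Q'$ of $\int_{z_0}^{z_1}(1+tb^*)\,\rmd z$. The integral of
$\omega^2$ over this domain is $\ell\cdot\area Q'$. By \eqref{e:mean},
the sum of these numbers is as close as we like to $V+t\|\nu\|$. It
remains to fill most of each domain with balls.
\end{proof}

\section{Spectral invariants}\label{s:ech}
The embedded contact homology of $(M,\xi)$ in the class $\Gamma$
contains an infinite sequence of non-zero homogeneous classes, each
mapped to its predecessor by the $U$-map~\cite{CGH}. Their spectral
invariants $c_k(\alpha')\geq0$, $k\geq0$, are defined for all positive
multiples $\alpha'=f\alpha$. By Gray stability they are then defined
along any path of contact forms starting at~$\alpha$. We need the
following properties.
\begin{itemize}
\item[(E1)] $c_k(\alpha')=\int_\Theta\alpha'$ for some orbit set
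$\Theta$ of $\alpha'$ in the class~$\Gamma$.
\item[(E2)] $(\min f)\,c_k(\alpha')\leq c_k(f\alpha')\leq
(\max f)\,c_k(\alpha')$ for $f>0$.
\item[(E3)] $c_k(\alpha')^2/2k\to\int_M\alpha'\wedge\rmd\alpha'$ as
$k\to\infty$.
\item[(E4)] If a finite disjoint union $(B,\omega)$ of balls embeds
symplectically in $((0,1)\times M,\rmd(r\alpha'))$, then
$c_k(\alpha')\geq c_k(B)$. Here the ECH capacities $c_k(B)$ satisfy
$c_k(B)^2/2k\to\int_B\omega^2$.
\end{itemize}
For (E1) and (E2) see~\cite{CGH}. Property (E3) is the Weyl law of
Cristofaro-Gardiner, Hutchings and Ramos~\cite{CGHR}. Property (E4) is
the inequality from which they derive the lower bound in (E3);
see~\cite[Section~3]{CGHR}.

The next lemma follows Irie~\cite{Ir}.

\begin{lem}\label{l:der}
For a smooth path of contact forms $\alpha_s$, the function
$c(s):=c_k(\alpha_s)$ is Lipschitz. For almost every~$s$ we have
$c'(s)\leq\max_\Theta\int_\Theta\dot\alpha_s$, where $\Theta$ runs
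over the orbit sets of $\alpha_s$ in the class $\Gamma$ with
$\int_\Theta\alpha_s=c(s)$.
\end{lem}

\begin{proof}
The Lipschitz property follows from~(E2). If $\alpha_s$ is
non-degenerate, it has finitely many orbit sets of bounded action.
These continue smoothly in~$s$, and the derivative of the action is
$\int_\Theta\dot\alpha_s$. So (E1) proves the lemma for paths that are
non-degenerate for almost all~$s$. Such paths are $C^\infty$-dense.
The integrated inequality passes to the limit by the Arzel\`a--Ascoli
theorem and Fatou's lemma.
\end{proof}

We shall use one more consequence of Arzel\`a--Ascoli. Suppose that
vector fields $X_n$ converge uniformly to~$R$, and that $\Theta_n$ are
orbit sets of $X_n$ in the class $\Gamma$ with bounded total period.
Then a subsequence converges, as measures, to an element of~$\OO$.

\begin{proof}[Proof of Proposition~\ref{p:link}]
Suppose that the supremum is finite. Fix $\delta>0$ smaller than
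$1/12$ and $\|\nu\|/100V$. By Remark~\ref{r:finite} and
\eqref{e:bound}, there is a measure $\nu'$ as in
Proposition~\ref{p:infl} with $\|\nu'\|\geq\|\nu\|/2$ and
\[ \lk(\Theta-\Theta_0,\nu')\leq C+\delta\|\Theta\|
\quad\text{for all $\Theta\in\OO$.} \]
Here $C$ denotes constants independent of $\Theta$, $k$ and~$n$.
Inflate along~$\nu'$. By (I2) and the case $s=0$ of (I1),
\[ \int b\,\rmd\Theta\leq C+2\delta\|\Theta\|
\quad\text{for all $\Theta\in\OO$.} \]

For $s\in[0,t]$, an orbit set $\Theta$ of $\alpha+s\beta_n$ of action
$A$ has $X_{n,s}$-period at most~$2A$. Given~$A_0$, compactness and
(I1) show the following for large~$n$: all such orbit sets in the
class $\Gamma$ with $A\leq A_0$ satisfy
\[ \int_\Theta\beta_n\leq C+6\delta A, \]
with $C$ independent of~$A_0$. Fix $k$ and take $A_0$ large. Then
Lemma~\ref{l:der} and Gronwall's inequality, together with (I3) and
(E4), give
\[ c_k(B)\leq c_k(\alpha+t\beta_n)\leq
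\rme^{6\delta t}\bigl(c_k(\alpha)+Ct\bigr) \]
for large~$n$. The outer terms do not depend on~$n$. Letting
$k\to\infty$ we find
\[ V+t\|\nu\|/4\leq\rme^{12\delta t}V\leq V+24\delta tV, \]
contrary to the choice of~$\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:mult}]
Suppose that the multiplicity of $\gamma$ is at most $m$
throughout~$\OO$. By the hypothesis and Remark~\ref{r:finite}, there
is a measure as in Proposition~\ref{p:infl} that contains $\gamma$
with weight $a>0$. Inflate along it and put
$\alpha_n:=\alpha+t\beta_n$. By (I1), (E3) and Lemma~\ref{l:der} there
is a constant $C_0$ with $c_k(\alpha_n)\leq C_0\sqrt k$ for all $n$
and all $k\geq1$.

We now lengthen the tube around~$\gamma$. In the notation of Step~2,
put $\hat\rho:=\rho/\eps'$. Let $g(\hat\rho)$ be smooth and
non-increasing, equal to $1$ for $\hat\rho\leq3/2$ and to $0$ for
$\hat\rho\geq7/4$. Consider the forms
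\[ \alpha_{n,s}:=\alpha_n+sg\,\rmd\tau,\qquad s\geq0. \]
On the shell $\{5/4\leq\hat\rho\leq7/4\}$, in the coordinates
$(\tau,\hat\rho,\theta)$, we have uniform convergence
\begin{align*}
\alpha_{n,s}&\longrightarrow(G+sg)\,\rmd\tau+ta\chi\,\zeta_0,\\
\rmd\alpha_{n,s}&\longrightarrow
s\,\rmd g\wedge\rmd\tau+ta\,\rmd\chi\wedge\zeta_0
\end{align*}
by~\eqref{e:slow}. Here $\zeta_0$ is the restriction of $\zeta$ to the
boundary torus, and $G=G(\tau)\geq1/2$ is continuous. The wedge
product of the two limits is
\[ ta\bigl((G+sg)\chi'-s\chi g'\bigr)\,
\rmd\tau\wedge\rmd\hat\rho\wedge\zeta_0>0. \]
Outside the shell we have only added a closed form that is
non-negative on $X(\alpha_n)$. So for $s$ in a bounded interval and
large~$n$, the $\alpha_{n,s}$ are contact forms. Moreover
$X(\alpha_{n,s})\to R$ uniformly, and
$\alpha_{n,s}(X(\alpha_{n,s}))\geq1/3$.

The limiting volume of the shell tends to infinity with~$s$. Fix $s_1$
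such that it exceeds $C_0^2+1$. Because the forms and their
differentials converge uniformly, Moser's argument shows that one
union of balls $B'$ with $\int_{B'}\omega^2>C_0^2$ embeds in
$((0,1)\times M,\rmd(r\alpha_{n,s_1}))$ for all large~$n$.

On the other hand, orbit sets of $\alpha_{n,s}$ in the class $\Gamma$
with bounded action subconverge to elements of~$\OO$. For large $n$
they therefore satisfy $\int_\Theta g\,\rmd\tau\leq m\|\gamma\|+1$. By
(E4) and Lemma~\ref{l:der},
\[ c_k(B')\leq C_0\sqrt k+s_1(m\|\gamma\|+1)
\quad\text{for all $k\geq1$.} \]
This contradicts the asymptotics of $c_k(B')$.
\end{proof}

\section{The homology classes of closed orbits}\label{s:hom}
It remains to prove Proposition~\ref{p:rev}. Let
$\KK\subset H_1(M;\R)$ be the convex cone of classes of measures. We
call a class \textbf{reversible} if it lies in the linear subspace
$\KK\cap(-\KK)$. We use the same word for measures, and for classes in
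spaces that map to~$M$. Any summand of a reversible measure is
reversible. In particular, the restriction of $\mu$ to any invariant
Borel set is reversible, and hence so is almost every ergodic
component of~$\mu$.

We have to show that closed orbits are reversible, and we may assume
$b_1(M)>0$. Then there are at least three closed orbits, since there
are always two~\cite{CGH}, and exactly two only on $S^3$ and lens
spaces~\cite{CGHHL1}. The fibration persists when we enlarge~$L$, so
we may take its fibre $\Sigma$ to be connected with $\chi(\Sigma)<0$.
The return map $f\colon\Sigma\to\Sigma$ is smooth and preserves the
integral of $\alpha$ over loops. The form $\rmd\alpha$ is an area form
on $\Int\Sigma$.

We shall freely replace $f$ by an iterate, and \emph{puncture}
$\Sigma$ by blowing up interior fixed points. The mapping torus $N$ of
$f$ always carries a flow that maps to the Reeb flow. So periodic
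points and invariant measures of $f$ have classes in~$\KK$.

\subsection{Horseshoes}
The following argument is in the spirit of the deviation bounds of
Addas-Zanata~\cite{AZ}.

\begin{lem}\label{l:ent}
A hyperbolic periodic point with a transverse homoclinic orbit is
reversible. So is every ergodic measure of positive entropy.
\end{lem}

\begin{proof}
By Katok's theorem \cite{Ka}, \cite[Supplement, \S S.5]{KH}, an
ergodic measure of positive entropy is a weak-$*$ limit of periodic
orbits lying in horseshoes. So it suffices to prove the first
statement, for a fixed point~$p$.

Let $\bar\Sigma\to\Sigma$ be the covering defined by
$\pi_1(\Sigma)\to H_1(M;\R)$. We write its deck transformations as
translations. Let $\bar f$ be the lift of $f$ fixing a point $\bar p$
over~$p$. It commutes with the deck transformations.

We may assume that $\bar p$ itself has a transverse homoclinic orbit.
Indeed, for large $k$ there is a point $p_k$ of period $k$ that
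follows the homoclinic orbit of $p$ once per period. Starting one of
these excursions a step early gives a transverse homoclinic orbit of
$p_k$ that lifts to a homoclinic orbit in~$\bar\Sigma$. Since
$[p]=[p_{k+1}]-[p_k]$, it is enough to treat the~$p_k$.

By the $\lambda$-lemma there is a small grid in $\bar\Sigma$ made of
five arcs $s_1,\dots,s_5$ of $W^s(\bar p)$ and five arcs
$u_1,\dots,u_5$ of $W^u(\bar p)$, numbered in order. Let $Q$ be its
outer rectangle, which we take to contain no translate of~$\bar p$.
Let $U$ be a small disc about $s_3\cap u_3$. Choose $n_0$ such that
for $n\geq n_0$ the arcs $\bar f^n(s_i)$ and $\bar f^{-n}(u_i)$ miss
all translates of~$Q$. A \emph{band} is a subrectangle of $Q$ that
contains $U$ and is bounded by pieces of $s_1$ and $s_5$ and by two
arcs of $W^u(\bar p)$, its \emph{unstable sides}.

For large~$m$, the map $\bar f^m$ takes suitable thin rectangles
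around $s_2$ and $s_4$ to thin strips along a piece of $W^u(\bar p)$
that contains $u_2$ and $u_4$ in its interior. Fix such an~$m$. Then
the $\bar f^m$-image of \emph{any} arc in $Q$ from $U\cup s_3$ to
$s_1\cup s_5$ contains two arcs that cross~$Q$, close to $u_2$ and
$u_4$ respectively.

Suppose that $\bar f^n(U)$ meets $U+a$ for some $n\geq n_0$. The
corresponding orbit segment, closed up in~$U$, has class $a+n[p]$. We
claim that
\begin{equation}\label{e:ret}
a+(n+m)[p]\in\KK.
\end{equation}
Put $F:=\bar f^n-a$ and let $Q'$ be a band. The rectangle $F(Q')$
meets the connected set $U\cup s_3$, but does not contain the point
$s_3\cap u_1$. So its boundary meets $U\cup s_3$. Its stable sides lie
outside~$Q$. Hence one of its unstable sides runs from $U\cup s_3$ to
the outside of~$Q$. This side cannot cross $u_1$ or~$u_5$, so it
contains an arc in $Q$ from $U\cup s_3$ to $s_1\cup s_5$. Thus the
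$\bar f^mF$-image of the unstable sides of $Q'$ contains the unstable
sides of another band. By induction and compactness, some forward
orbit of $\bar f^mF$ stays in~$Q$. Averaging along this orbit gives a
measure that proves~\eqref{e:ret}.

For some $l>m$, the open set $U\cap\bar f^{-l}(U)$ contains a point of
$W^s(\bar p)$. Let $U'$ be a neighbourhood of this point in that set,
so small that its projection to $\Sigma$ does not return to itself
before time $l+n_0$. Each first return consists of a segment of class
$l[p]$, followed by a segment to which \eqref{e:ret} applies. So its
class lies in $(l-m)[p]+\KK$. The average of these classes over $U'$
lies in the same convex set. This average is a positive multiple of
the class of the volume on the saturation of~$U'$, and hence
reversible. It follows that $[p]$ is reversible.
\end{proof}

\subsection{Pseudo-Anosov pieces}
After passing to an iterate, the canonical reducing curves of $f$ cut
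$\Sigma$ into pieces of negative Euler characteristic on each of which
$f$ is, up to isotopy, the identity or
pseudo-Anosov~\cite[Chapter~13]{FM}.

\begin{lem}\label{l:pA}
Let $P\subset N$ be the mapping torus of a pseudo-Anosov piece. Then
every class in $H_1(P;\R)$ is reversible.
\end{lem}

\begin{proof}
Let $\Phi$ be the pseudo-Anosov map. Its regular periodic orbits span
$H_1(P;\R)$. Indeed, by Fried~\cite{Fr} the closed cone they generate
is dual to the cone on a fibred face of the Thurston norm ball, and
the latter cone contains no line.

Let $x$ be a regular periodic point, and $x'$ a second one in a small
foliated rectangle about~$x$. Let $g,h\in\pi_1(P)$ be high powers of
the corresponding elements. In the universal cover of the piece, the
associated lifts of powers of $\Phi$ map the rectangle across itself.
So every positive word in $g,h$ is represented by a regular periodic
point of~$\Phi$. Such a point forms an essential Nielsen
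class~\cite{JG}. Hence every positive word is represented by a closed
orbit of the flow on~$N$.

The manifold $P$ is hyperbolic by Thurston's theorem. The two lifts
have unique and distinct fixed points, so $g$ and $h$ are
non-peripheral and do not commute. Being high powers, they generate a
Schottky group. The group $\pi_1(N)$ is hyperbolic relative to its
maximal graph manifold pieces and the remaining tori~\cite{Da}, and
$\langle g,h\rangle$ is an undistorted subgroup without parabolic
elements. Such a subgroup is stable~\cite{Tr}, that is, its geodesics
are uniformly Morse in~$\pi_1(N)$.

The flow lines in the universal cover of $N$ are uniform
quasi-geodesics, because the lifted fibration is a Lipschitz function
that grows along them at a definite rate. So the closed orbits just
found stay within a uniform distance of the paths spelled by their
words. Taking limits, we see that every bi-infinite positive word is
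shadowed by a flow line within this distance.

For $j\in\N$, the flow lines that shadow words in $g^j$ and $g^jh$
form a compact invariant subset of~$N$. It has positive entropy, since
the number of words grows exponentially. By the variational principle
it carries an ergodic measure of positive entropy. Up to scale, the
class of this measure is $[g]+\eps_j[h]$ with $0\leq\eps_j\leq1/j$.
These classes are reversible by Lemma~\ref{l:ent}, and hence so is
their limit~$[g]$.
\end{proof}

\subsection{Twisted curves}
Let $c$ be a reducing curve or a boundary circle, and $T_c\subset N$
its mapping torus. A \emph{slope} is a class in $H_1(T_c;\R)$ of
degree one over~$S^1$. An identity piece adjacent to $c$ determines a
slope on that side of~$c$, namely the class of its circle fibres. If
$c\subset\partial\Sigma$, we assign to the outer side of $c$ the slope
of the flow on~$T_c$. We call $c$ \textbf{twisted} if it has no
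pseudo-Anosov side and its two slopes differ. Every reducing curve
without a pseudo-Anosov side is twisted.

For twisted~$c$, let $A_c$ be the annular covering of $\Int\Sigma$
defined by~$c$, and $\hat f$ the lift of $f$ to~$A_c$. The ideal
boundary of a hyperbolic metric compactifies $A_c$ to a closed
annulus, to which $\hat f$ extends. Rotation numbers of $\hat f$ are
slopes. On the two boundary circles they are the two slopes of~$c$,
since lifts of isotopic maps agree at infinity. This has two
consequences.
\begin{itemize}
\item[(T1)] Every rational slope strictly between those of $c$ is the
rotation number of a periodic point in~$A_c$, and of a fixed point if
the slope is integral.
\item[(T2)] Consider a fixed point in $A_c$ whose slope differs from
both slopes of~$c$. The corresponding lift of $f$ to the universal
cover fixes only two points at infinity, the ends of the axis of~$c$.
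\end{itemize}
Here (T1) is the Poincar\'e--Birkhoff theorem in the form
of~\cite{Gu}. It applies because $\hat f$ is exact, so that no
essential circle is disjoint from its image under an iterate.

We shall use the following result of Le Calvez and
Tal~\cite[Theorems A and~C]{LCT}. For a homeomorphism, there is a
\emph{Birkhoff connection} from $x$ to $x'$ if every neighbourhood of
$x$ has a forward iterate meeting any given neighbourhood of~$x'$. Two
points lie in the same \emph{Birkhoff class} if they lie on a cycle of
such connections.

\begin{thm}[Le Calvez--Tal]\label{t:LCT}
Consider a homeomorphism of the open annulus that is isotopic to the
identity and has no compact invariant set of positive entropy. Then
recurrent points have rotation numbers, which depend continuously on
the point. Two periodic points in the same Birkhoff class of the end
compactification have the same rotation number.
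\end{thm}

\begin{lem}\label{l:twist}
If $c$ is twisted, every class in $H_1(T_c;\R)$ is reversible.
\end{lem}

\begin{proof}
Suppose not. Then at most one slope is reversible. If there is one, we
call it~$\rho_0$.

\smallskip
\textbf{Step 1: Puncturing.}
We first describe what happens to $c$ when $\Sigma$ is punctured at
further fixed points. In the old surface the new reducing curves form
a periodic system, so $c$ can be made disjoint from them. Suppose that
$c$ is not parallel there to one of them or to a boundary circle. Then
it is non-peripheral in one of the new pieces, with discs filled in.
This piece cannot be an identity piece, since $c$ is a canonical
reducing curve. It cannot be pseudo-Anosov either, by
Lemma~\ref{l:pA}.

So $c$ is replaced by a chain of one or more curves, all parallel to
$c$ in the old surface and invariant under $f$ up to isotopy. By
Lemma~\ref{l:pA}, none of them has a pseudo-Anosov side. The chain
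begins and ends with the two old slopes.

\smallskip
\textbf{Step 2: We may assume that $A_c$ contains no reversible
periodic point.}
This is automatic unless $\rho_0$ exists and is rational. In that case
choose a rational slope $\rho_1\neq\rho_0$ strictly between the slopes
of~$c$. Pass to an iterate for which $\rho_0$ and $\rho_1$ are
integral. In this step, fixed points and slopes refer to this
iterate~$f$, even if the normal forms require a further one.

The homology class is locally constant on the fixed point set of~$f$.
So the reversible and the irreversible fixed points form disjoint
compact sets $Z$ and~$Z'$. Puncture $\Sigma$ at a finite $\eps$-dense
subset of $Z\cap\Int\Sigma$, with $\eps$ small and less than the
distance between $Z$ and~$Z'$. The intermediate pieces in the chain
that replaces $c$ have fibres homologous to new punctures, so they
have slope~$\rho_0$. Hence $\rho_1$ lies strictly between the slopes
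of some curve $c'$ in the chain.

By (T1) there is a fixed point of slope $\rho_1$ in~$A_{c'}$. It
projects to a point of~$Z'$, at which we puncture once more. The piece
containing this puncture is an identity piece by Lemma~\ref{l:pA}.
When the puncture is filled in, a power of the corresponding lift of
$f$ fixes the limit set of that piece. By (T2), the filled piece is an
annulus parallel to~$c'$. Thus $c'$ splits into two twisted curves,
with slope $\rho_1$ between them. For one of these, say $c''$, neither
slope equals~$\rho_0$.

Suppose that $A_{c''}$ contains a fixed point of slope~$\rho_0$, lying
over $x\in Z$. Join $x$ to a nearest puncture in $Z$ by a segment $I$
of length at most~$\eps$. Both its endpoints are fixed and $\eps$ is
small, so $f(I)$ is $C^1$-close to~$I$. Apart from their common
endpoint, both arcs then lie in the open disc of radius $|I|$
about~$x$, which contains no puncture. Hence the lift of $f$ fixing a
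lift of $x$ preserves a lift of the boundary circle at that puncture.
By (T2) this circle is parallel to~$c''$. That is absurd, since $c''$
is essential in the original surface.

So there is no fixed point of slope $\rho_0$ in $A_{c''}$. By
Brouwer's translation theorem there is no periodic point of that slope
either. We replace $c$ by~$c''$.

\smallskip
\textbf{Step 3: The contradiction.}
Suppose that $\hat f$ had a compact invariant set of positive entropy.
By Katok's theorem it would have a hyperbolic periodic point with a
transverse homoclinic orbit, contrary to Lemma~\ref{l:ent} and Step~2.
So Theorem~\ref{t:LCT} applies.

By (T1) there are periodic points $x_1,x_2,x_3\in A_c$ with distinct
irreversible slopes. The slope of almost every recurrent point of
$\hat f$ is reversible, being the class of a typical ergodic component
of the volume. By the continuity of the rotation number, almost no
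point near $x_i$ is recurrent. Compact subsets of $A_c$ have finite
area. So by the Hopf decomposition, almost every point near $x_i$
tends to an end of $A_c$ in each time direction.

Since $\hat f$ is exact, equal areas cross an essential circle in the
two directions. The recurrent orbits contribute equally to both, and
so do the orbits that return to the end they came from. Hence, if a
set of positive area travels from one end to the other, some orbit
travels in the opposite direction.

It follows that each $x_i$ lies in the Birkhoff class of one of the
two ends. So two of the $x_i$ lie in the same Birkhoff class, contrary
to Theorem~\ref{t:LCT}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:rev}]
Suppose that the closed orbit $\gamma$ is irreversible, and let
$\gamma'$ be any closed orbit. Include both in~$L$. By Lemmas
\ref{l:pA} and~\ref{l:twist}, a boundary circle over $\gamma$ is
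untwisted and lies in an identity piece. The fibre of this piece is
therefore irreversible. By the same lemmas, the piece is bounded by no
reducing curve and by no twisted boundary circle. So it is all
of~$\Sigma$, and the flow on every boundary torus has the slope of the
fibre. This means that
\[ [\gamma']/\deg\gamma'=[\gamma]/\deg\gamma\neq0
\quad\text{in $H_1(M;\R)$,} \]
where $\deg$ is the integral of $\rmd p(R)$ over a lift of the orbit,
for the fibration $p$ we started with.

The degree of a closed orbit is at least a fixed positive multiple of
its period. Hence the orbit sets in the class $\Gamma$ have bounded
action. This contradicts (E1) and~(E3), and completes the proof of
Proposition~\ref{p:rev} and of the theorems.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACH} C. Abbas, K. Cieliebak and H. Hofer, The Weinstein
conjecture for planar contact structures in dimension three,
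\emph{Comment. Math. Helv.} \textbf{80} (2005).

\bibitem{AZ} S. Addas-Zanata, Uniform bounds for diffeomorphisms of
the torus and a conjecture of Boyland, \emph{J. London Math. Soc.}
\textbf{91} (2015).

\bibitem{AM} M. R. R. Alves and M. Mazzucchelli, From curve shortening
to flat link stability and Birkhoff sections of geodesic flows,
preprint (2024).

\bibitem{BEV} K. L. Baker, J. B. Etnyre and J. Van Horn-Morris,
Cabling, contact structures and mapping class monoids,
\emph{J. Differential Geom.} \textbf{90} (2012).

\bibitem{BHS} D. Bechara Senior, U. L. Hryniewicz and
P. A. S. Salom\~ao, On the relation between action and linking,
\emph{J. Mod. Dyn.} \textbf{17} (2021).

\bibitem{CDHR} V. Colin, P. Dehornoy, U. Hryniewicz and A. Rechtman,
Generic properties of $3$-dimensional Reeb flows: Birkhoff sections
and entropy, \emph{Comment. Math. Helv.} \textbf{99} (2024).

\bibitem{CDR} V. Colin, P. Dehornoy and A. Rechtman, On the existence
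of supporting broken book decompositions for contact forms in
dimension~$3$, \emph{Invent. Math.} \textbf{231} (2023).

\bibitem{CM} G. Contreras and M. Mazzucchelli, Existence of Birkhoff
sections for Kupka--Smale Reeb flows of closed contact $3$-manifolds,
\emph{Geom. Funct. Anal.} \textbf{32} (2022).

\bibitem{CGHHL1} D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings
and H. Liu, Contact three-manifolds with exactly two simple Reeb
orbits, \emph{Geom. Topol.} \textbf{27} (2023).

\bibitem{CGHHL2} D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings
and H. Liu, Proof of Hofer--Wysocki--Zehnder's two or infinity
conjecture, arXiv:2310.07636.

\bibitem{CGH} D. Cristofaro-Gardiner and M. Hutchings, From one Reeb
orbit to two, \emph{J. Differential Geom.} \textbf{102} (2016).

\bibitem{CGHR} D. Cristofaro-Gardiner, M. Hutchings and
V. G. B. Ramos, The asymptotics of ECH capacities,
\emph{Invent. Math.} \textbf{199} (2015).

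\bibitem{Da} F. Dahmani, Combination of convergence groups,
\emph{Geom. Topol.} \textbf{7} (2003).

\bibitem{FM} B. Farb and D. Margalit, \emph{A Primer on Mapping Class
Groups}, Princeton University Press (2012).

\bibitem{Fr} D. Fried, Fibrations over $S^1$ with pseudo-Anosov
monodromy, \emph{Ast\'erisque} \textbf{66--67} (1979).

\bibitem{GZ} H. Geiges and K. Zehmisch, How to recognise a $4$-ball
when you see one, \emph{M\"unster J. Math.} \textbf{6} (2013).

\bibitem{GZ2} H. Geiges and K. Zehmisch, Symplectic cobordisms and the
strong Weinstein conjecture, \emph{Math. Proc. Cambridge Philos. Soc.}
\textbf{153} (2012).

\bibitem{Gh} \'E. Ghys, Right-handed vector fields \& the Lorenz
attractor, \emph{Jpn. J. Math.} \textbf{4} (2009).

\bibitem{Gu} L. Guillou, Th\'eor\`eme de translation plane de Brouwer
et g\'en\'eralisations du th\'eor\`eme de Poincar\'e--Birkhoff,
\emph{Topology} \textbf{33} (1994).

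\bibitem{HWZ} H. Hofer, K. Wysocki and E. Zehnder, The dynamics on
three-dimensional strictly convex energy surfaces,
\emph{Ann. of Math.} \textbf{148} (1998).

\bibitem{Hr} U. L. Hryniewicz, A note on Schwartzman--Fried--Sullivan
theory, with an application, \emph{J. Fixed Point Theory Appl.}
\textbf{22} (2020).

\bibitem{Ir} K. Irie, Equidistributed periodic orbits of
$C^\infty$-generic three-dimensional Reeb flows,
\emph{J. Symplectic Geom.} \textbf{19} (2021).

\bibitem{JG} B. Jiang and J. Guo, Fixed points of surface
diffeomorphisms, \emph{Pacific J. Math.} \textbf{160} (1993).

\bibitem{Ka} A. Katok, Lyapunov exponents, entropy and periodic orbits
for diffeomorphisms, \emph{Publ. Math. IH\'ES} \textbf{51} (1980).

\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the
Modern Theory of Dynamical Systems}, with a supplement by A. Katok and
L. Mendoza, Cambridge University Press (1995).

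\bibitem{LM} F. Lalonde and D. McDuff, The classification of ruled
symplectic $4$-manifolds, \emph{Math. Res. Lett.} \textbf{3} (1996).

\bibitem{LCT} P. Le Calvez and F. A. Tal, Topological horseshoes for
surface homeomorphisms, \emph{Duke Math. J.} \textbf{171} (2022).

\bibitem{Sch} S. Schwartzman, Asymptotic cycles, \emph{Ann. of Math.}
\textbf{66} (1957).

\bibitem{Ta} C. H. Taubes, The Seiberg--Witten equations and the
Weinstein conjecture, \emph{Geom. Topol.} \textbf{11} (2007).

\bibitem{Tr} H. C. Tran, On strongly quasiconvex subgroups,
\emph{Geom. Topol.} \textbf{23} (2019).
\end{thebibliography}

\end{document}
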